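\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{remark}[lemma]{Remark}
\def\ZZ{\mathbb Z}\def\QQ{\mathbb Q}\def\RR{\mathbb R}\def\CC{\mathbb C}
\def\PP{\mathbb P}\def\TT{\mathbb T}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cO{\mathcal O}\def\cV{\mathcal V}
\def\cX{\mathcal X}\def\cY{\mathcal Y}\def\m{\mathfrak m}
\def\Stab{\operatorname{Stab}}\def\Pic{\operatorname{Pic}}
\def\End{\operatorname{End}}\def\uEnd{\operatorname{\mathcal E\mathit{nd}}}
\def\Spec{\operatorname{Spec}}\def\ch{\operatorname{ch}}
\def\Car{\operatorname{Car}}\def\add{\operatorname{add}}
\title{Canonical bases for conical symplectic resolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
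Generalizing conjectures of Lusztig, Hikita predicted that the equivariant $K$-theory of a conical symplectic resolution with isolated torus fixed points has a bar involution and a canonical basis for every generic slope. For hypertoric varieties this basis comes from the tilting bundle of McBreen--Webster and \v Spenko--Van den Bergh.

We construct the involution and the basis for every such resolution that has a polarization and an analogue of matrix transposition. The involution comes from a tilting bundle that lives on both sides of a flop. The basis is obtained by counting jumping lines of a vector bundle on $\PP^1\times\PP^1$.
\end{abstract}
\maketitle

\section{Introduction}
We work over $\CC$, except where we reduce modulo $p$. Let $\pi:X\to Y$ be a projective symplectic resolution of a normal affine variety of dimension $2n$. Suppose that $S=G_m$ acts on $X$, grades $\CC[Y]$ positively, and gives the symplectic form weight $2$. Let $T$ be a torus with a Hamiltonian action on $X$ that commutes with $S$ and has a finite fixed point set $X^T$. Put
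\[
\TT=T\times S,\qquad A=\ZZ[X(T)],\qquad K=K_\TT(X).
\]
Tori act on sections by pullback and $v$ is the standard character of $S$. Thus $K$ is a module over $A[v^{\pm1}]$, with Euler form $\langle a,b\rangle=\chi(a^\vee\otimes b)\in A((v))$.

As in \cite{Hi} we assume that $X$ has a polarization. A chamber $C\subset\operatorname{Lie}(T)_\RR$ and a generic \emph{slope} in $\Pic(X)_\RR$ then determine stable classes $\Stab_C(x)\in K$, $x\in X^T$ (see \S\ref{sec:stab}).

An ample line bundle $L$ determines a $\TT$-equivariant \emph{twistor deformation} $\cX\to\mathbb A^1$ of $X$, to which $L$ extends \cite{Ka,Na}. Let $\cY$ be its affinization. A \emph{transposition} is an automorphism of $\cY$ over $\mathbb A^1$ which commutes with $S$, inverts the action of $T$, fixes the $T$-fixed points, and takes $L$ to $L^{-1}$ on the smooth locus. \emph{We assume throughout that transpositions exist for all $L$ in some non-empty open subcone of the ample cone.} See Remark \ref{rem:ex} for examples.

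\begin{theorem}\label{th:main}
Fix a generic slope.
\begin{enumerate}
\item\label{m1} There is an $A$-linear involution $\beta$ of $K$ such that $\beta(va)=v^{-1}\beta(a)$ and
\[
\beta(\Stab_C(x))\in\pm v^{\ZZ}\Stab_{-C}(x)\qquad\text{for all $C$ and $x$.}
\]
It is unique up to a factor in $\pm v^\ZZ$.
\end{enumerate}
Put $(a\|b)=\langle\beta a,b\rangle$. For a suitable choice of this factor the following hold.
\begin{enumerate}\setcounter{enumi}{1}
\item\label{m2} For every $C$ there are multiples $\Delta_C(x)\in\pm v^\ZZ\Stab_C(x)$ which are orthonormal for $(-\|-)$. The transition matrix between two chambers has entries in $A[[v]]$, and modulo $v$ it is a signed monomial matrix.
\item\label{m3} $K$ has an $A[v^{\pm1}]$-basis $(F_x)_{x\in X^T}$ with
\[
\beta F_x=F_x,\qquad (F_x\|F_y)\in\delta_{xy}+vA[[v]].
\]
Given $C$, it may be chosen so that $F_x\in\Delta_C(x)+\sum_yvA[[v]]\Delta_C(y)$.
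\item\label{m4} The \emph{signed canonical basis} $\{a\in K\mid\beta a=a,\ (a\|a)\in1+vA[[v]]\}$ consists of the elements $\pm e^\lambda F_x$, $\lambda\in X(T)$. In particular it is a signed $\ZZ[v^{\pm1}]$-basis of $K$.
\end{enumerate}
\end{theorem}

Lusztig defined such involutions for Slodowy varieties and conjectured that canonical bases exist \cite{Lu}. This was proved by Bezrukavnikov and Mirkovi\'c \cite{BM}, using perverse sheaves on the affine flag variety of the Langlands dual group. Quiver varieties of type $ADE$ were treated in \cite{VV} by means of quantum affine algebras. Hikita formulated the general conjectures and proved them for hypertoric varieties \cite{Hi}, where the basis consists of the summands of the tilting bundles of \cite{MW,SVdB}. Further cases appear in \cite{DK,Ts}. The proof below uses neither a dual variety nor a quantum group.

Part \eqref{m1} is \cite[Conjecture 1.1]{Hi}, except that Hikita prescribes the signs and the powers of $v$ in terms of a symplectic dual of $X$. We do not assume that a dual exists and we do not verify his formula. By uniqueness, only one normalization (up to a common factor) can be independent of the chamber. Part \eqref{m4} is the basis statement in \cite[Conjecture 1.2]{Hi}; our $v$ is his $v^{-1}$.

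\begin{remark}
The latter conjecture also predicts that the $F_x$ are the classes of the summands of a tilting bundle. Its endomorphism ring would then be Koszul, as in \cite{SVdB}. We do not prove this stronger statement.
\end{remark}

\begin{remark}\label{rem:ex}
For $T^*(G/P)$ the general fibre of $\cY$ is a semisimple orbit, and minus the Chevalley involution is a transposition. For hypertoric varieties and for Nakajima varieties of arbitrary quivers, with the dilation action of $S$, take $L$ in the GIT chamber (this is an open cone by Kirwan surjectivity; see \cite{MN} for quivers). In the first case one exchanges each coordinate with its dual. In the second case one uses $(B,\bar B,i,j)\mapsto(\bar B^t,B^t,j^t,i^t)$. This preserves the components of the fixed locus, since they are quiver varieties of a covering quiver and hence are determined by dimension vectors \cite{CB}.
\end{remark}

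Several ingredients are borrowed. The tilting bundles in \S\ref{sec:tilt} are an equivariant, two-sided version of Kaledin's \cite{Ka}. The idea that a quantization parameter divided by $p$ should be a slope is due to Bezrukavnikov and Okounkov, and our use of Cartan subquotients follows \cite{BLPW,Lo}. The shape of $\beta$ is modelled on \cite{Lu}. Viewing a canonical basis as a trivialization of a bundle on $\PP^1$ restates Kashiwara's notion of a balanced triple.

\section{The stable basis on $X$}\label{sec:stab}
Write $a_x$ for the restriction of $a\in K$ to $x\in X^T$. Let $\tau$ and $\overline{(-)}$ be the involutions of the fraction field of $A[v^{\pm1}]$ that invert the characters of $T$ and of $S$ respectively, and let $(-)^\vee$ be their composition. By localization
\begin{equation}\label{eq:loc}
\langle a,b\rangle=\sum_{x}a_x^\vee b_x/\Lambda_x,\qquad\Lambda_x=\prod_w(1-e^w),
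\end{equation}
where $w$ runs over the cotangent weights at $x$. These come in pairs with $e^we^{w'}=v^2$. Hence
\begin{equation}\label{eq:serre}
\langle a,b\rangle=v^{-2n}\langle b,a\rangle^\vee.
\end{equation}

The module $K$ is free of rank $N=|X^T|$ on the closures of the Bia\l ynicki-Birula cells of a generic contracting cocharacter, and it embeds in $\bigoplus_xA[v^{\pm1}]$. For $\nu\in C$ let $X_C$ be the union of the attracting cells of $\nu$. Let $K_C\subset K$ be the span of the closures of these cells, so that $K/K_C=K_\TT(X\setminus X_C)$. The set $X_C$ is cut out by those homogeneous generators $f$ of $\CC[Y]$ that have negative $\nu$-weight. Their Koszul complex shows that
\begin{equation}\label{eq:ann}
K/K_C\ \text{ is annihilated by }\ D_C=\prod_f(1-e^{\operatorname{wt}f})\in1+vA[v].
\end{equation}
Since $Y^T=\{0\}$, the intersection $X_C\cap X_{-C}=\pi^{-1}(0)$ is projective.

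We lift slopes to $T$-equivariant fractional line bundles $s$, with weights $s_x\in X(T)_\QQ$, and we absorb half the determinant of the polarization into $s$. Let $\Pi_x=\sum[-\alpha/2,\alpha/2]$, the sum being over the $n$ pairs $\pm\alpha$ of $T$-weights of $T_xX$. The stable classes exist by \cite[\S3.2]{Ok}. After multiplication by a fractional character of $T$ that depends on $x$ and $s$, but not on $C$, the class $\Stab_C(x)$ becomes a class $\sigma_C(x)$ with the following properties.
\begin{enumerate}
\item[(S1)] It is supported on the attracting cells of the points $y\le x$ in the attraction order.
\item[(S2)] $\sigma_C(x)_x$ is a signed monomial times $\prod_{\langle C,w\rangle<0}(1-e^w)$.
\item[(S3)] For every $y$, the Newton polytope of $\sigma_C(x)_y$ in $X(T)_\RR$ lies in $s_y+\Pi_y$.
\end{enumerate}
The generic slopes form open \emph{alcoves} on which $\Stab_C(x)$ is constant \cite{OS}, so we may take $s$ rational. By (S1) and (S2) the $\Stab_C(x)$ form a basis of $K_C$.

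Fix an ample bundle $H$. Call a cocharacter $\nu$ of $T$ \emph{generic} if it is non-zero on all tangent weights and on all non-zero differences $H_x-H_y$. Let $\deg_\nu$ be the top $\nu$-degree, extended to fractions. Put $w_x=\max_{\Pi_x}\nu$. Then $\deg_\nu\Lambda_x=2w_x$, and $w_x$ is the same for $\nu$ and $-\nu$.

\begin{lemma}\label{lem:stab}
Let $\nu$ be generic.
\begin{enumerate}
\item There is $\epsilon>0$, uniform for $s$ in a compact subset of an alcove, such that $\deg_\nu\sigma_C(x)_y\le\langle\nu,s_y\rangle+w_y-\epsilon$ for $y\ne x$.
\item The matrix $\langle\sigma_{-C}(x),\sigma_C(y)\rangle$ is diagonal, and only the term $x$ of \eqref{eq:loc} contributes to its $x$-th entry.
\item Let $\nu\in C$ and $G=(\langle\sigma_C(x),\sigma_C(y)\rangle)_{x,y}$. Then the entries of $G-1$ have negative $\deg_{-\nu}$, and those of $G-v^{-2n}$ have negative $\deg_\nu$.
\end{enumerate}
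\end{lemma}
\begin{proof}
If $y<x$ then $H_y\ne H_x$. Applying (S3) to $s$ plus and minus a small multiple of $H$ gives (1). So in the sum \eqref{eq:loc} for $\langle\sigma_{\pm C}(x),\sigma_C(y)\rangle$, the term at $z$ has negative $\deg_{\nu}$ and negative $\deg_{-\nu}$ unless $x=y=z$. In (2) the sum is a Laurent polynomial, because $X_C\cap X_{-C}$ is projective. Hence it vanishes for $x\neq y$. The last claim of (2) holds since the orders for $C$ and $-C$ are opposite. In (3) the remaining term is $\prod_{\langle\nu,w\rangle<0}(1-e^{-w})/(1-v^2e^{-w})$.
\end{proof}

\section{The tilting bundles on $\cX^\pm$}\label{sec:tilt}
Fix an ample $L$ with a transposition $\iota$, and let $u$ be the coordinate on $\mathbb A^1$. It has $S$-weight $2$. The map $\cX\to\cY$ is an isomorphism over $u\ne0$, and the $G_m$-torsor of $L$ on $\cX$ is symplectic \cite[Lemmas 2.2, 2.5]{Ka}. Taking a homogeneous component, we may assume that this symplectic form is $G_m\times T$-invariant of $S$-weight $2$.

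Put $\cX^+=\cX$. Let $\cX^-$ be $\cX$ with the inverse action of $T$ and with its map to $\cY$ composed with $\iota$. Denote the special fibres by $X^\pm$. The $\cX^\pm$ are small resolutions of $\cY$, and they agree over its smooth locus $U$. We have $\dim(\cY\setminus U)\le2n-2$, and $L|_U$ extends to an anti-ample bundle on $\cX^-$. The $T$-fixed locus of $\cX^\pm$ consists of $N$ disjoint sections over $\mathbb A^1$. This identifies the fixed points of $X^+$ and $X^-$. Since $\iota$ fixes $\cY^T$, the identification is the identity of $X^T$.

\begin{proposition}\label{prop:tilt}
Let $\nu$ be generic and let $\Omega\subset\Pic(X)_\RR$ be open and non-empty. There is an $L$ such that, after reduction to a suitable algebraically closed field of any characteristic $p\gg0$, there are $\TT$-equivariant vector bundles $E_1^\pm,\dots,E_N^\pm$ on $\cX^\pm$, non-zero representations $V_i$ of a finite cover of $T$, and a slope $s\in\Omega$ with the following properties.
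\begin{enumerate}
\item $\bigoplus_iE_i^\pm$ is a tilting bundle, and $E_i^+|_U\cong E_i^-|_U$ equivariantly.
\item For every $x\in X^T$ we have an equality of $T$-characters
\[
\sum_i\ch(E^\pm_i|_x)\ch V_i=e^{s_x}\prod_{\pm\alpha}\frac{e^{\alpha/2}-e^{-\alpha/2}}{e^{\alpha/2p}-e^{-\alpha/2p}}.
\]
\item Let $i(x)$ be the index of the summand in (2) that contains the unique monomial of lowest $\nu$-degree. Then $x\mapsto i(x)$ is a bijection. The same holds for $-\nu$.
\end{enumerate}
\end{proposition}

\begin{proof}
Choose $L$ in the given open cone such that the closed geodesic spanned by $L$ in the torus $\Pic(X)_\RR/\Pic(X)$ meets every translate of a fixed small ball whose closure lies in $\Omega$. The constants $c$ and $m$ below depend on $L$ and $\nu$, but not on $p$.

\medskip\noindent\emph{Step 1: one quantization for both sides.}
Let $M$ be the union of the $G_m$-torsors of $L$ over $\cX^+$ and $\cX^-$. It is an open subset of the normal affine variety $\bar M=\Spec\bigoplus_{j\in\ZZ}\Gamma(U,L^j)$, which has dimension $2n+2$. Its complement is the fixed locus of $G_m$. This embeds in $\cY\setminus U$, so it has codimension at least $4$. The symplectic form extends to the smooth locus of $\bar M$. By the codimension bound, $\bar M$ has symplectic and hence rational singularities \cite[\S1]{Be}.

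Now reduce to an algebraically closed field $k$ of characteristic $p\gg0$. Then $\bar M$ is $F$-rational \cite{Ha}, so it is Cohen--Macaulay and $F$-injective. Hence $H^1(M,\cO)=H^2(M,\cO)=0$. Moreover Frobenius is injective on $H^3(M,\cO)$, because this group embeds in a sum of top local cohomology modules at points of codimension $4$. It follows that $H^2(M,\cO/\cO^p)=0$.

Contraction with the Euler field of $S$ gives a $G_m\times T$-invariant primitive of the symplectic form. We recall the following from \cite[Lemma 3.10, \S4]{BK} and \cite[\S2]{BV}. Such a primitive determines, functorially, a torsor on the Frobenius twist $M'$ under a group $\mathsf G_0$. Frobenius-constant quantizations of $M$ correspond to lifts of this torsor to $\varprojlim\mathsf G_j$, the automorphism group of the restricted Weyl algebra over $k[[h]]$. The map $\mathsf G_1\to\mathsf G_0$ splits. For $j\geq2$ the kernel of $\mathsf G_j\to\mathsf G_{j-1}$ is a vector group with associated sheaf $\cO_M/\cO_M^p$.

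We lift the torsor on the stack $M'/(G_m\times T)$. The obstructions lie in $H^2(M,\cO/\cO^p)^{G_m\times T}=0$. This gives a $G_m\times T$-equivariant quantization $\cO_h$ of $M$. It is locally free over $\cO_{M'}[[h]]$ and becomes an Azumaya algebra when $h$ is inverted.

Let $\cA_j$ be its part of $G_m$-weight $j$, which deforms $L^j$. We have $\cA_j\otimes_{\cA_0}\cA_l=\cA_{j+l}$. The module $\Gamma(\cA_j)$ is the same on $\cX^+$ and on $\cX^-$, and it surjects onto $\Gamma(U,L^j)$ since $H^1(M,\cO)=0$. Also $H^{>0}(\cA_0)=0$ on both sides, since this is true for $\cO$.

Let $R=k[\cY']$, with irrelevant ideal $\m$. Let $\Bbbk$ be an algebraic closure of $k((h))$ and let $\hat R$ be the $\m$-adic completion of $R\otimes\Bbbk$. By Grothendieck's existence theorem and the flat base change $R[[h]]\to\hat R$, the $\cA_j$ give vector bundles $\hat\cA_j$ on $\hat\cX^\pm=(\cX^\pm)'\times_R\hat R$. The reductions in the statement will be the varieties $(\cX^\pm)'_\Bbbk$. The torus $T$ acts on them through Frobenius, so from their point of view the $T$-weights of $\cO_h$ are divided by $p$.

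\medskip\noindent\emph{Step 2: blocks and characters.}
A geometric fibre of our Azumaya algebra is $\End(W)$, where $W=\bigoplus_{a\in\ZZ/p}W_a$ is graded by $\mu_p\subset G_m$. All graded pieces of $\End(W)$ have the same dimension, so all $W_a$ have dimension $p^n$. Thus $\hat\cA_0$ is Azumaya over a $\ZZ/p$-torsor on $\hat\cX^\pm$. This torsor is trivial by the Artin--Schreier sequence. We obtain $T$-invariant idempotents $e_a$ with $\hat\cA_je_a=e_{a+j}\hat\cA_j$, and Azumaya algebras $\cB_a=\hat\cA_0e_a$.

Now take a point of $M$ over $x\in X^T$, and twist the $T$-action by $G_m$ so that it fixes this point. Then $\End(W)$ has the same $\mu_p\times T$-character as the Frobenius neighbourhood of the point. This character is
\[
p\,(1+z+\dots+z^{p-1})\,g\,\tau(g),\qquad g=\prod_{\pm\alpha}(1+e^{\alpha/p}+\dots+e^{(p-1)\alpha/p}).
\]
Evaluating at the non-trivial complex $p$-th roots of unity $z$ shows that all $W_a$ have the same $T$-character $f$. Evaluating at $z=1$ gives $f\tau(f)=g\tau(g)$. Every irreducible factor of $g$ is a cyclotomic polynomial in a monomial, hence is associated to its image under $\tau$. So $f$ is a monomial times $g$.

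\medskip\noindent\emph{Step 3: equivariance and splitting.}
Let $\cB$ be a $T$-equivariant Azumaya algebra on $\hat\cX^+$ with $H^1(\cB/\cO)=0$, or a $T$-equivariant vector bundle with $H^1(\uEnd\cB)=0$. We claim that it comes from a $T\times S$-equivariant object on $(\cX^+)'_\Bbbk$, after replacing $S$ by a finite cover (compare \cite[Theorem 1.8]{Ka}).

Let $I_j$ be the linear algebraic group of pairs consisting of $g\in S$ and a $T$-equivariant isomorphism $g^*\cB\cong\cB$ modulo $\m^j$. Since $\cB$ is rigid, the family $g^*\cB$ is trivial over the formal neighbourhood of $1\in S$. So $I_j\to S$ is surjective. Replace $I_j$ by the stable image of the reduced identity components of the $I_l$, $l\gg j$. The transition maps are now surjective with unipotent kernels, so we can choose maximal tori that map isomorphically to each other. A cocharacter of this torus with non-trivial image in $S$ gives the required action on the formal completion. Since $S$ grades $R$ positively, the resulting object algebraizes. This proves the claim.

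The claim applies to $\cB_0$. A generic contracting cocharacter has an open attracting cell, which is an affine space. The fibre of $\cB_0$ at its origin contains an idempotent of rank one and degree zero. This lifts to the cell, because the sections of degree zero form a finite-dimensional algebra which surjects onto the degree zero part of the fibre. So the Brauer class of $\cB_0$ is generically trivial, hence trivial, and $\cB_0=\uEnd(\mathcal E_0)$. The bundle $\mathcal E_0$ is equivariant, since the Picard group is discrete and central extensions of a torus by $G_m$ split.

For $a\in\ZZ$ put $\mathcal E_a=\hat\cA_ae_0\otimes_{\cB_0}\mathcal E_0$. Then $\uEnd(\mathcal E_a)=\cB_a$ has no higher cohomology, and $\mathcal E_{a+p}=\mathcal E_a\otimes L$. By the claim we may regard $\mathcal E_a$ as an equivariant bundle on $(\cX^+)'_\Bbbk$. Extend it reflexively from $U$ to the other side. Its completed endomorphism sheaf there is again the Azumaya algebra $\cB_a$, so the extension is a vector bundle without higher self-extensions.

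By Step 2, the character of $\mathcal E_a$ at $x$ is the right-hand side of (2) for some $s_x(a)$, and $s_x(a)=s_x(0)+aL_x/p$. Here $s(0)=p^{-n}\det\mathcal E_0$. This is a slope, since the Picard group is spanned by closures of cells and so is unchanged by reduction.

\medskip\noindent\emph{Step 4: discarding boundedly many $a$.}
For an algebra $B$ graded by $\nu$ put $\Car(B)=B^0/\sum_{j>0}B^jB^{-j}$. It acts on the lowest degree part of any finite-dimensional graded $B$-module. Let $B=\Gamma(\cA_0)/\m\Gamma(\cA_0)$. This algebra is finite over $k[[h]]$, and $B\otimes\Bbbk=\prod_{a\in\ZZ/p}\End(\mathcal E_a)/\m$. The algebra $\Car(B)/h$ is a quotient of the coordinate ring $k[\cY^\nu]$ of the fixed point scheme, which is finite over $k[u]$.

(i) Fix $j$. The ideal $\Gamma(L^j)\Gamma(L^{-j})$ contains a power of $u$. Hence the quotient of $\Car(B)$ by the image of $\Gamma(\cA_j)\Gamma(\cA_{-j})$ has rank at most a constant $c$ over $k[[h]]$. A non-zero finite-dimensional graded algebra has non-zero $\Car$. So for all but $c$ residues $b$ we have $e_b\in\Gamma(\hat\cA_j)\Gamma(\hat\cA_{-j})$, which means that $\mathcal E_b\in\add\mathcal E_{b-j}$.

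(ii) Consider the map $\Car(B)\to\prod_x\Car(\cA_0|_x)$. Modulo $h$ it is induced by $k[\cY^\nu]\to\prod_xk[u]$, whose cokernel has dimension bounded independently of $p$. After tensoring with $\Bbbk$, its target is the product over all $x$ and $a$ of the endomorphisms of the lowest line in $\mathcal E_a|_x$. So for all but boundedly many residues $a$, the algebra $\Car(\End(\mathcal E_a)/\m)$ acts on these $N$ lines by $N$ distinct characters. The same holds for $-\nu$.

\medskip\noindent\emph{Step 5: generation.}
Before reducing modulo $p$, choose an exact sequence
\[
P_{2n+2}\to\dots\to P_0\to\cO\to0
\]
on $\cX^+$, where $P_l$ is a sum of copies of $L^{-j_l}$ and $0<j_l\le m$. Take the $j_l$ so large that each image, twisted by the corresponding $L^{j_l}$, has no $H^1$. Then the sequence lifts to right $\cA_0$-modules, with $\cA_{-j}$ in place of $L^{-j}$. Tensor it with $\mathcal E_b$. As $\operatorname{Ext}^{2n+3}$ vanishes, $\mathcal E_b$ lies in the thick subcategory generated by $\mathcal E_{b-1},\dots,\mathcal E_{b-m}$. On $\cX^-$ the same holds with $\mathcal E_{b+1},\dots,\mathcal E_{b+m}$.

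By (i), for all but boundedly many residues $a$ we have $\mathcal E_{a+j}\in\add\mathcal E_a$ for all $|j|\le m$. For such $a$, the thick subcategory generated by $\mathcal E_a$ on $\hat\cX^\pm$ contains $\mathcal E_a\otimes L^{\pm j}$ for all $j\ge0$. Hence $\mathcal E_a$ is a tilting bundle on $\hat\cX^\pm$. By $S$-equivariance it is also one before completion.

\medskip\noindent\emph{Step 6.}
By the choice of $L$, the number of residues $a$ with $s(a)\in\Omega+\Pic(X)$ tends to infinity with $p$. Choose one that was not discarded, and twist $\mathcal E_a$ by a line bundle so that its slope lies in $\Omega$. Write it as $\bigoplus_iE_i\otimes V_i$, where the $E_i$ are indecomposable and pairwise non-isomorphic as non-equivariant bundles. Twisting by characters, we may assume that the $E_i$ are equivariant for $\TT$ itself. There are $N=\operatorname{rk}K$ of them, and (1) and (2) hold.

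The $V_i$ are the simple modules of $\End(\mathcal E_a)/\m$. Therefore $\Car$ acts on the lowest line of $\mathcal E_a|_x$ as it does on the lowest line of $V_{i(x)}$. So (3) follows from (ii).
\end{proof}

\section{Proofs}
\begin{proof}[Proof of Theorem \ref{th:main}\eqref{m1} and \ref{th:main}\eqref{m2}]
Fix a generic $\nu$ and a ball $\Omega$ with closure in the given alcove. Apply Proposition \ref{prop:tilt} with $p$ so large that $w_x/p<\epsilon$ for all $x$, where $\epsilon$ is as in Lemma \ref{lem:stab} for both $\nu$ and $-\nu$. For $p\gg0$ the submodules $K_C\subset K\subset\bigoplus_xA[v^{\pm1}]$ are unchanged by reduction, since they are spanned by closures of cells.

The bundles $\bigoplus E_i^\pm$ have the same endomorphism ring $\Lambda$. As in \cite{SVdB}, they restrict to tilting bundles on $X^\pm$ with endomorphism ring $\Lambda/u$. We get an equivalence between the equivariant derived categories of $X^+$ and $X^-$ which is linear over $Y$. The induced map $\Psi:K_\TT(X^+)\to K_\TT(X^-)$ is an isometry which sends $E_i^+$ to $E_i^-$ and preserves the submodules $K_C$. The group $T\times\{\pm1\}$ fixes the $N$ sections pointwise, so its characters on $E_i^+|_x$ and $E_i^-|_x$ agree. Hence $(\Psi a)_x\equiv a_x$ modulo $v^2-1$.

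Let $\iota^*:K_\TT(X^-)\to K$ be the tautological $\tau$-semilinear bijection, and define
\[
\beta(a)=(\iota^*\Psi a)^\vee.
\]
This is an $A$-linear bijection of $K$ which inverts $v$. It satisfies
\begin{equation}\label{eq:beta}
\langle\beta a,\beta b\rangle=\tau\langle b,a\rangle,\qquad(\beta a)_x\equiv a_x\bmod v^2-1.
\end{equation}
Put $\sigma^+_C=\sigma_C$, and define $\sigma^-_C(x)$ by $\iota^*\sigma_C^-(x)=\sigma_{-C}(x)^\vee$. These classes satisfy (S1)--(S3) and Lemma \ref{lem:stab} on $X^-$, with the same $s_x$. Write
\[
\Psi\sigma^+_C(y)=\sum_x\sigma_C^-(x)Q_{xy}.
\]
Both $Q$ and its inverse have Laurent polynomial entries. We claim that $Q$ is diagonal.

Put $G^\pm_{iy}=\langle E_i^\pm,\sigma_C^\pm(y)\rangle$, so that $G^+=G^-Q$. Let $d_i=\deg_\nu\ch V_i^*$. By Proposition \ref{prop:tilt}(2),
\[
\deg_\nu(E^\pm_i)_z^\vee+d_i\le-\langle\nu,s_z\rangle+(1-1/p)w_z,
\]
with equality exactly when $i=i(z)$. Combining this with \eqref{eq:loc} and Lemma \ref{lem:stab}(1) gives
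\[
\deg_\nu G^\pm_{iy}+d_i+w_y/p\le0,\qquad\text{with equality exactly when }i=i(y).
\]
So after the same rescaling of rows and columns, $G^+$ and $G^-$ have entries of degree at most $0$. By Proposition \ref{prop:tilt}(3), their parts of degree $0$ are invertible and supported on the same permutation. It follows that $\deg_\nu Q_{xy}<(w_x-w_y)/p$ for $x\ne y$. The same inequality holds for $-\nu$.

A non-zero Laurent polynomial has $\deg_\nu+\deg_{-\nu}\ge0$. Hence an off-diagonal entry $Q_{xy}$ vanishes unless $w_x>w_y$. This also holds for the matrix $Q'$ attached to $-C$. But $\Psi$ is an isometry, so by Lemma \ref{lem:stab}(2) the matrix $Q^{-1}$ agrees with the transpose of $Q'^\vee$ up to diagonal factors. Thus $Q$ is triangular in both directions, which proves the claim.

So $\beta\sigma_C(x)$ is a signed monomial times $\sigma_{-C}(x)$. By \eqref{eq:beta}, (S2) and (S3), this monomial lies in $\pm v^\ZZ$. By Lemma \ref{lem:stab}(2), the matrix $(\sigma_C(x)\|\sigma_C(y))$ is diagonal with signed monomial entries. At $v=\pm1$ its $x$-th entry equals $\sigma_C(x)_x^\vee\sigma_C(x)_x/\Lambda_x=1$. So this entry is an even power of $v$, and rescaling gives orthonormal classes $\Delta_C(x)$.

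By \eqref{eq:beta} and \eqref{eq:serre},
\[
\langle\beta^2\Delta_C(x),\beta\Delta_C(y)\rangle=\tau\langle\Delta_C(y),\beta\Delta_C(x)\rangle=v^{-2n}\delta_{xy}=\langle\Delta_C(x),\beta\Delta_C(y)\rangle.
\]
Hence $\beta^2=1$, and we may take $\Delta_{-C}=v^n\beta\Delta_C$.

By \eqref{eq:ann}, the transition matrix $J$ from $\Delta_C$ to $\Delta_{C'}$ has entries in $A((v))$. It satisfies $\tau(J)^tJ=1$. We now use the following observation.
\begin{itemize}
\item[$(*)$] If $c_x\in A((v))$ and $\sum_x\tau(c_x)c_x\in1+vA[[v]]$, then all $c_x$ lie in $A[[v]]$. Modulo $v$, one of them is $\pm e^\lambda$ and the others vanish.
\end{itemize}
Indeed, for $c\in A$ the constant term of $\tau(c)c$ is the sum of the squares of the coefficients of $c$; apply this to the lowest order in $v$. This proves \eqref{m2}.

Finally, let $\beta'$ be another map as in \eqref{m1}. Then $\beta'\beta$ is diagonal in the stable bases for both $C$ and $-C$. By (S1) it is therefore diagonal in the fixed point basis, with entries $c_x\in\pm v^\ZZ$. The $c_x$ are the restrictions of $\beta'\beta(\cO_X)\in K$. If a $\TT$-invariant curve joins $x$ and $y$, then $c_x=c_y$ on its generic stabilizer, which surjects onto $S$. Such curves connect all fixed points, since $\pi^{-1}(0)$ is connected and projective. So $\beta'\beta$ is a scalar.
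\end{proof}

For the remaining parts we fix $C$. We replace $T$ by a finite cover on which the fractional characters of \S\ref{sec:stab} are defined, and we multiply $\Delta_{\pm C}(x)$ by these characters. Write $\Delta_\pm$ for the resulting rows of classes, and put $\beta\Delta_+=\Delta_+B$. Orthonormality says that $B^{-1}$ is the transpose of $G^\vee$, where $G$ is the Gram matrix of $\Delta_+$ for the Euler form. So for generic $\nu\in C$, Lemma \ref{lem:stab}(3) gives
\begin{equation}\label{eq:B}
\deg_\nu(B-1)<0,\qquad\deg_{-\nu}(B-v^{-2n})<0.
\end{equation}

Regard $K\otimes\QQ$ as a vector bundle on $G_m\times T$, with coordinate $v$ on the first factor. By \eqref{eq:ann}, $\Delta_+$ is a frame of it near $v=0$, and $\beta\Delta_+$ is a frame near $v=\infty$. These frames extend it to a vector bundle $\cV$ on $\PP^1\times T$. The theorem will follow from the next result.

\begin{proposition}\label{prop:triv}
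The bundle $\cV$ is trivial on every fibre of $\PP^1\times T\to T$.
\end{proposition}

We need one length computation. Fix a generic $\nu\in C$ and put $X_\pm=X_{\pm C}$. Let $\mathsf K(-)$ denote the Grothendieck group, tensored with $\QQ$, of coherent sheaves that are equivariant for $G_m\times S$, where $G_m$ acts through $\nu$.

\begin{lemma}\label{lem:length}
The module $\mathsf K(X\setminus X_+)$ has finite rank $b$ over $\QQ[v^{\pm1}]$, and
\[
\dim_\QQ\mathsf K(X\setminus(X_+\cup X_-))=2nb.
\]
\end{lemma}
\begin{proof}
Let $\gamma=(\gamma_1,\gamma_2)$ run over the primitive cocharacters of $G_m\times S$ with $\gamma_1,\gamma_2>0$. Let $Z$ run over the components of the sets $X^\gamma\setminus\pi^{-1}(0)$. There are finitely many $Z$.

For $y\in X\setminus X_+$, consider the ratios of $\nu$-weight to $S$-weight of the non-constant homogeneous functions that do not vanish at $y$. The smallest ratio is negative; write it as $-\gamma_2/\gamma_1$. Then $y$ is attracted by $\gamma$ to some $Z$. This stratifies $X\setminus X_+$ by the attracting sets of the $Z$, which are affine bundles over them. If $y\in X_-\setminus X_+$ then the largest ratio is negative as well. In the same way, $X_-\setminus X_+$ is stratified by the repelling sets of the $Z$. In both cases, ordering the strata by the ratio and then by the weight of $H$ gives a filtration by closed subsets.

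We have $\mathsf K(Z)=\mathsf K^0(Z)[z^{\pm1}]$, where $z$ is a character of $\gamma$-weight one and $\mathsf K^0$ is the part of $\gamma$-weight zero. The dimension $r_Z$ of $\mathsf K^0(Z)$ is finite. Indeed, it is a finitely generated module over a Laurent polynomial ring in one variable, since $X^\gamma$ is paved by cells, and it is torsion by the argument for \eqref{eq:ann}. So $\mathsf K(Z)$ has rank $\gamma_2r_Z$ over $\QQ[v^{\pm1}]$.

Let $w^+_Z$ and $-w^-_Z$ be the sums of the positive and of the negative conormal $\gamma$-weights of $Z$. The volume form has $\gamma$-weight $2n\gamma_2$, so $w_Z^+-w_Z^-=2n\gamma_2$. Consider the direct image and restriction maps
\[
\mathsf K(X_-\setminus X_+)\xrightarrow{\ i\ }\mathsf K(X\setminus X_+)\xrightarrow{\ \rho\ }\bigoplus_Z\mathsf K(Z).
\]
For the two filtrations, $\rho$ and $\rho i$ are triangular. Their diagonal entries are the Koszul classes of the conormal bundles of the strata. These are Laurent polynomials in $z$ with invertible extreme coefficients, of width $w_Z^-$ and $w_Z^+$ respectively. Hence $\rho$ and $\rho i$ are injective, with cokernels of dimension $\sum r_Zw_Z^-$ and $\sum r_Zw_Z^+$. So $b=\sum\gamma_2r_Z$, and the cokernel of $i$ has dimension $2nb$.
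\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:triv}]
Pull $\cV$ back along $\nu$, and let $t$ be the coordinate on the source of $\nu$. Extend the result over the generic points of the lines $t=0,\infty$ using the frame $\Delta_+$, and then extend reflexively. We get a vector bundle on $\PP^1_v\times\PP^1_t$, which we again denote by $\cV$.

Put $\cV_\pm=\cO(-n,0)\cdot\Delta_\pm$, where $\cO(-n,0)$ is the sheaf of functions vanishing to order $n$ along $v=\infty$. The transition matrix $J=v^nB$ from $\Delta_+$ to $\Delta_-$ is regular and invertible at the generic points of all four boundary lines. For $t=0,\infty$ this is \eqref{eq:B}. For $v=0$ it is Theorem \ref{th:main}\eqref{m2}. For $v=\infty$ it follows from $\bar J=J^{-1}$, which expresses $\beta^2=1$.

Hence $\cV_\pm\subset\cV$. By \eqref{eq:ann}, $\cV/\cV_\pm$ is supported on closures of curves $v^jt^{\mp l}=1$ with $j,l>0$. For the upper sign these meet the boundary only in $(0,0)$ and $(\infty,\infty)$. For the lower sign they meet it only in the other two corners.

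On the line $t=\infty$, therefore, $\cV$ has the frame $\Delta_+$ for $v\ne\infty$ and the frame $\beta\Delta_+$ for $v\ne0$. By \eqref{eq:B} the two frames coincide there. So $\cV$ is trivial on this line.

We also obtain an exact sequence
\[
0\to\cV_+\cap\cV_-\to\cV_+\oplus\cV_-\to\cV\to\mathcal F\to0,
\]
in which $\mathcal F$ is supported away from the boundary. Thus $\mathcal F=\mathsf K(X\setminus(X_+\cup X_-))$, which has length $2nb$ by Lemma \ref{lem:length}.

By orthonormality, $(-\|-)$ gives perfect pairings $\tau^*\cV_\pm\otimes\cV_\pm\to\cO(-2n,0)$. The dual of a sum of lattices is the intersection of their duals, so
\[
\cV_+\cap\cV_-\cong\tau^*\cV^\vee(-2n,0).
\]
Twist the exact sequence by $\cO(n-1,-1)$. Then $\cV_\pm$ have Euler characteristic zero. By Serre duality, $\cV_+\cap\cV_-$ and $\cV$ have the same Euler characteristic. We conclude that
\[
\chi(\cV(n-1,-1))=nb.
\]
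On a general line $v=\mathrm{const}$ the bundle $\cV_+$ is trivial and has colength $b$ in $\cV$. So $\cV(0,-1)$ has Euler characteristic $b$ on such a line. Subtracting $n$ of these lines gives
\[
\chi(\cV(-1,-1))=nb-nb=0.
\]

Push $\cV(-1,-1)$ forward to $\PP^1_t$. Since $\cV$ is trivial on the line $t=\infty$, the zeroth direct image vanishes and the first is torsion. Its length is $-\chi(\cV(-1,-1))=0$. So $\cV$ is trivial on every line $t=\mathrm{const}$.

Return to $\PP^1\times T$. We have seen that $\cV$ has degree zero on the fibres. The fibres on which it is non-trivial lie over the zero set of a Laurent polynomial $\theta$, the determinant of the cohomology of $\cV(-1)$. We have shown that $\theta(\nu(t))$ has no zeros for every generic $\nu\in C$. Choosing $\nu$ to separate the exponents of $\theta$, we find that $\theta$ is a non-zero monomial.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}\eqref{m3} and \ref{th:main}\eqref{m4}]
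By Proposition \ref{prop:triv}, the global sections of $\cV$ map isomorphically to the sections over $\{c\}\times T$, for every $c\in\PP^1(\QQ)$. Let $F_x$ be the global section with value $\Delta_+(x)$ at $v=0$. The $F_x$ form a basis of $K\otimes\QQ$. The involution $\beta$ preserves the global sections, and by \eqref{eq:beta} it is the identity at $v=1$. Hence $\beta F_x=F_x$.

Write $F=\Delta_+P$, so that $P=B\bar P$. By \eqref{eq:ann}, the entries of $P$ have denominator $D_C$. So their expansions in powers of $v$ and in decreasing $\nu$-degree agree. Let $P_j$ and $B_j$ be the parts of $\nu$-degree $j$. Then $P_j-\delta_{j0}$ involves only positive powers of $v$, and by \eqref{eq:B}
\[
P_j-\bar P_j=\sum_{l>j}B_{j-l}\bar P_l.
\]
The $B_j$ have integer coefficients, again by \eqref{eq:ann}. By descending induction, so do the $P_j$. Hence $F_x\in K$, and $P-1$ has entries in $vA[[v]]$. This gives $(F_x\|F_y)\in\delta_{xy}+vA[[v]]$.

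The determinant of $F$ with respect to a basis of $K$ is an integer times a monomial. Its lowest coefficient in $v$ equals that of the determinant of $\Delta_+$, which divides $D_C^N$. So the integer is $\pm1$, and $F$ is a basis of $K$.

The kernel of the finite cover of $T$ acts on the whole construction. By uniqueness, $F_x$ transforms by the same character as $\Delta_+(x)$. Dividing by the fractional characters therefore returns us to the original torus, and \eqref{m3} follows.

Finally, let $a=\sum c_xF_x$ lie in the signed canonical basis. Apply $(*)$ to the coordinates of $a$ with respect to $\Delta_C$. We find that $c_x\in A[v]$ and that $a\equiv\pm e^\lambda F_x$ modulo $v$ for some $x$. Since $\bar c_x=c_x$, the $c_x$ do not involve $v$. This proves \eqref{m4}.
\end{proof}

\begin{thebibliography}{BLPW}
\bibitem[Be]{Be} A. Beauville, \emph{Symplectic singularities}, Invent. Math. 139 (2000).
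\bibitem[BK]{BK} R. Bezrukavnikov and D. Kaledin, \emph{Fedosov quantization in positive characteristic}, J. Amer. Math. Soc. 21 (2008).
\bibitem[BM]{BM} R. Bezrukavnikov and I. Mirkovi\'c, \emph{Representations of semisimple Lie algebras in prime characteristic and the noncommutative Springer resolution}, Ann. of Math. 178 (2013).
\bibitem[BV]{BV} E. Bogdanova and V. Vologodsky, \emph{On the Bezrukavnikov--Kaledin quantization of symplectic varieties in characteristic $p$}, arXiv:2011.08259.
\bibitem[BLPW]{BLPW} T. Braden, A. Licata, N. Proudfoot and B. Webster, \emph{Quantizations of conical symplectic resolutions II}, Ast\'erisque 384 (2016).
\bibitem[CB]{CB} W. Crawley-Boevey, \emph{Geometry of the moment map for representations of quivers}, Compositio Math. 126 (2001).
\bibitem[DK]{DK} I. Dumanski and V. Krylov, \emph{Noncommutative resolutions of affine Schubert varieties in type A and canonical bases}, arXiv:2606.15981.
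\bibitem[Ha]{Ha} N. Hara, \emph{A characterization of rational singularities in terms of injectivity of Frobenius maps}, Amer. J. Math. 120 (1998).
\bibitem[Hi]{Hi} T. Hikita, \emph{Elliptic canonical bases for toric hyper-K\"ahler manifolds}, arXiv:2003.03573.
\bibitem[Ka]{Ka} D. Kaledin, \emph{Derived equivalences by quantization}, Geom. Funct. Anal. 17 (2008).
\bibitem[Lo]{Lo} I. Losev, \emph{On modular categories $\mathcal O$ for quantized symplectic resolutions}, arXiv preprint, 2017.
\bibitem[Lu]{Lu} G. Lusztig, \emph{Bases in equivariant $K$-theory}, I and II, Represent. Theory 2 (1998) and 3 (1999).
\bibitem[MW]{MW} M. McBreen and B. Webster, \emph{Homological mirror symmetry for hypertoric varieties I}, arXiv preprint, 2018.
\bibitem[MN]{MN} K. McGerty and T. Nevins, \emph{Kirwan surjectivity for quiver varieties}, Invent. Math. 212 (2018).
\bibitem[Na]{Na} Y. Namikawa, \emph{Poisson deformations of affine symplectic varieties}, Duke Math. J. 156 (2011).
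\bibitem[Ok]{Ok} A. Okounkov, \emph{Inductive construction of stable envelopes}, arXiv:2007.09094.
\bibitem[OS]{OS} A. Okounkov and A. Smirnov, \emph{Quantum difference equation for Nakajima varieties}, Invent. Math. 229 (2022).
\bibitem[\v SVdB]{SVdB} \v S. \v Spenko and M. Van den Bergh, \emph{Tilting bundles on hypertoric varieties}, arXiv preprint, 2018.
\bibitem[Ts]{Ts} W. Tseu, \emph{Canonical tilting bundles: the first nonabelian examples}, arXiv:2407.16555.
\bibitem[VV]{VV} M. Varagnolo and E. Vasserot, \emph{Canonical bases and quiver varieties}, Represent. Theory 7 (2003).
\end{thebibliography}
\end{document}
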